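# Stripe order and ground state energy of a two dimensional dipolar Bose gas at the critical tilt

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two dimensional bosons with parallel dipole moments when the tilt approaches, or equals, the critical value beyond which the gas collapses. Starting from the many body Hamiltonian, we prove that a large harmonically trapped gas forms stripes. We determine the stripe spacing, the density profile and the ground state energy to leading order, with exact constants. At the critical angle the classical energy vanishes, and the stripes are sustained by transverse zero point motion. The energy per particle then grows as $N^{10/17}$ in the trap and as $\rho^{10/7}$ in the uniform gas, in place of the classical laws $N^{3/5}$ and $\rho^{3/2}$. Our formulas cover the whole crossover between these regimes. In the uniform gas we also prove that, in the same limit, the condensate fraction vanishes and a weak pinning potential removes the superfluid response.

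## I. Introduction

Magnetic atoms and polar molecules interact through a potential that decays slowly and depends on direction [1]. In a planar gas polarized by an external field, the anisotropy is controlled by the angle $\Theta$ between the dipoles and the plane.

Lowering $\Theta$ has two effects. Below $\Theta_c=\arccos(1/\sqrt3)$ the strictly two dimensional gas collapses, and slightly above $\Theta_c$ it forms stripes. Stripes were found in simulations of the uniform Bose gas [2,3], where their superfluidity has been disputed [4,5]. They have also been observed in a quasi two dimensional experiment [6].

In this work we consider the trapped gas. Three particles were treated by exact diagonalization in [7]. Ruggeri [8] simulated up to 100 bosons and found stripes for $\Theta\lesssim60^\circ$, together with a reduced superfluid fraction. We prove that stripes form at large particle number near $\Theta_c$ and at $\Theta_c$ itself, and we obtain their spacing and energy in closed form.

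The closest analytical work is classical. The energy of tilted dipoles was minimized among lattices in [9,10]. Hansen et al. [10] noted that quantum fluctuations must become important near $\Theta_c$, and left that regime open. Rigorous stripe theorems are known for classical spin systems and continuum functionals [11,12]. The recent proof of universal optimality of the triangular lattice [13] covers classical vertical dipoles, but not tilted ones. We know of no earlier proof of stripe formation for the Bose Hamiltonian studied here, and no earlier derivation of its equation of state at $\Theta_c$.

Section II defines the system and the quantities that describe the stripes. Section III develops the energy bounds. Section IV states and proves the results and compares them with [8]. Section V contains our conclusions.

## II. Physical system

We use the oscillator units of [8]. The dipoles have strength $D$ and lie in the $xz$ plane, so that

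$$
H_N=\sum_{i=1}^N\Big(-\tfrac12\nabla_i^2+\tfrac12r_i^2\Big)+D^2\sum_{i<j}V(\mathbf r_i-\mathbf r_j),
$$

$$
V(\mathbf r)=\frac{\epsilon}{r^3}+(1-\epsilon)\frac{y^2}{r^5}\ \ge\ \frac{y^2}{r^5},\qquad \epsilon=1-3\cos^2\Theta\in[0,1].
$$

The critical angle corresponds to $\epsilon=0$. Operators are defined by their quadratic forms. We write $E_N$ for the bosonic ground state energy and $H_N^0$ for the Hamiltonian without the trap.

The following picture motivates our definitions; it is not assumed in the proofs. Take a chain along $x$ with line density $\lambda$ and spacing $a=1/\lambda$. Adding the zero point energy of its transverse phonons to its classical energy gives, per particle,

$$
u(\lambda)=\kappa D\lambda^{5/2}+\zeta(3)\,\epsilon D^2\lambda^3, \tag{1}
$$

$$
\kappa=\frac1\pi\int_0^\pi\!\sqrt{S(k)}\,dk\simeq0.92,\qquad S(k)=\sum_{j\ge1}\frac{1-\cos jk}{j^5}.
$$

Parallel chains at distance $b$ repel with energy $AD^2\lambda/b^2$ per particle, where $A=\frac43\zeta(2)=2\pi^2/9$. At density $\rho=\lambda/b$ we therefore define

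$$
e(\rho)=\min_{\lambda>0}\Big[u(\lambda)+\frac{AD^2\rho^2}{\lambda}\Big]. \tag{2}
$$

At the minimum, the stripe spacing, energy per particle, chemical potential and pressure are

$$
b^2=\frac{AD^2}{u'},\qquad e=u+\lambda u',\qquad \mu=u+3\lambda u',\qquad P=2\rho\lambda u' . \tag{3}
$$

Any one of $\lambda,\rho,\mu$ determines the others. We have $P=\rho(\mu-e)$ and $dP/d\mu=\rho$, and $P$ is convex in $\mu$. The logarithms of these quantities have bounded derivatives with respect to $\ln\mu$.

Our small parameter is the aspect ratio $\sigma=a/b=1/(\rho b^2)$. By (3),

$$
A\sigma^2=3\zeta(3)\epsilon+\tfrac52\kappa\,(D^2\lambda)^{-1/2}.
$$

Thus $\sigma\to0$ exactly when $\epsilon\to0$ and $\rho D^4\to\infty$. With $C,c$ denoting positive absolute constants, we will often use

$$
\tfrac52u\le\lambda u'\le3u,\qquad \epsilon\le C\sigma^2,\qquad \lambda^2\le C\sigma^2u. \tag{4}
$$

In the trap we evaluate (3) at the local chemical potential $\mu_N-r^2/2$, and set $\rho=P=0$ beyond the radius $R=\sqrt{2\mu_N}$. The normalization and the candidate energy are

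$$
N=\int\rho\,d^2r=2\pi P(\mu_N),\qquad
\mathcal E_N=\int\rho\Big(e+\frac{r^2}2\Big)d^2r=\mu_NN-\int P\,d^2r. \tag{5}
$$

They satisfy $d\mathcal E_N/dN=\mu_N$ and $c\mu_NN\le\mathcal E_N\le\mu_NN$.

To detect stripes, take a continuous function $\varphi$ of compact support and put

$$
\Delta_i(\varphi)=\sigma\sum_j\varphi\Big(\frac{\mathbf r_j-\mathbf r_i}{b}\Big)-\sum_{k\in\mathbb Z}\int\varphi(x,k)\,dx. \tag{6}
$$

We call a sequence of states **striped** if $\Delta_1(\varphi)\to0$ in probability for every such $\varphi$. This means that, seen from a typical particle on the scale $b$, the gas fills the lines $y=kb$ uniformly with line density $\lambda$ and leaves the space between them empty.

## III. Analytical method

In this section $\lambda$ is fixed, $\sigma$ is smaller than an absolute constant, and

$$
\delta=\sigma^{1/7},\qquad \ell=a/\delta,\qquad h=\delta a .
$$

The lower bounds do not use permutation symmetry.

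### A. Localization

For $0<\tau\le\frac12$ choose a smooth even function $0\le\chi\le1$ that equals 1 for $|s|\le(1-\tau)/2$ and vanishes for $|s|\ge(1+\tau)/2$. We require $\sum_k\chi(s-k)^2=1$ and $|\chi'|\le C/\tau$.

On a grid with spacings $L_x,L_y$, products of rescaled copies of $\chi$ give functions $\chi_\alpha$ with $\sum_\alpha\chi_\alpha^2=1$. Each is supported in a *cell* with sides $(1+\tau)L_x$ and $(1+\tau)L_y$. The IMS formula [14] reads, for either Cartesian derivative,

$$
\sum_\alpha\|\partial(\chi_\alpha\psi)\|^2=\|\partial\psi\|^2+\int\sum_\alpha|\partial\chi_\alpha|^2|\psi|^2 .
$$

Applied to every particle, it replaces $\Psi$ by the mixture of the pieces $\Psi\prod_i\chi_{\alpha_i}(\mathbf r_i)$. In effect, particle $i$ receives the random label $\alpha$ with probability $\chi_\alpha(\mathbf r_i)^2$. The distribution of positions is unchanged, and the kinetic energy per particle rises by at most $C[\tau\min(L_x,L_y)]^{-2}$.

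We call this *localizing with width $\tau$*. Since $V\ge0$, interactions between different labels may be dropped in a lower bound. We will also average over translations of the grid, as in [15].

### B. The energy of a chain

Let $K_n=-\frac12\sum_i\partial_{y_i}^2+D^2\sum_{i<j}V(\mathbf r_i-\mathbf r_j)$, so that $K_n\le H_n^0$. The first lemma shows that irregular spacing cannot lower the zero point energy. Its last step is the convexity argument known for classical chains [16].

**Lemma 1.** *There is an absolute constant $C_0$ such that, on wave functions confining $n$ particles to a rectangle of length $X$ and height $Y$,*

$$
K_n\ge(1-\epsilon)(n-C_0)\,u\Big(\frac{n}{X+nY}\Big).
$$

*Proof.* Fix the coordinates $x_1\le\dots\le x_n$. The distance between particles $i$ and $i+j$ is at most $d_{ij}=x_{i+j}-x_i+Y$. Hence

$$
\frac{K_n}{1-\epsilon}\ge-\frac12\sum_i\partial_{y_i}^2+D^2\!\!\sum_{1\le i<i+j\le n}\Big[\frac{\epsilon}{d_{ij}^3}+\frac{(y_{i+j}-y_i)^2}{d_{ij}^5}\Big].
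$$

Define

$$
\kappa_j=\frac1{\pi j^5}\int_0^\pi\frac{1-\cos jk}{\sqrt{S(k)}}\,dk,\qquad u_j(\lambda)=\kappa_jD\lambda^{5/2}+j^{-3}\epsilon D^2\lambda^3 .
$$

Then $\sum_ju_j=u$. Since $S(k)\ge2k^2/\pi^2$, we have $\kappa_j\le Cj^{-4}$, and so $4\sum_jju_j\le C_0u$ for an absolute $C_0$.

Let $\beta_{ij}\in\ell^2(\mathbb Z)$ be defined by $\beta_{ij}\cdot y=y_{i+j}-y_i$. Let $v_{ij}$ be the real vector with Fourier series $j^{-5/2}\hat\beta_{ij}(k)/\sqrt{2S(k)}$. As $|\hat\beta_{ij}|^2=2(1-\cos jk)$, Parseval's identity gives

$$
\sum_{i\in\mathbb Z,\,j\ge1}|v_{ij}\cdot z|^2=|z|^2,\qquad v_{ij}\cdot\beta_{ij}=\sqrt2\,j^{5/2}\kappa_j .
$$

We apply the first identity to $z=\nabla_y\Psi$, extended by zeros. This assigns the kinetic energy $\frac12\|v_{ij}\cdot\nabla_y\Psi\|^2$ to each pair. The uncertainty relation $2\|v\cdot\nabla_y\Psi\|\,\|(\beta\cdot y)\Psi\|\ge|v\cdot\beta|\,\|\Psi\|^2$ then yields

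$$
\tfrac12\|v_{ij}\cdot\nabla_y\Psi\|^2+\frac{D^2}{d_{ij}^5}\|(\beta_{ij}\cdot y)\Psi\|^2\ge\kappa_jD\Big(\frac j{d_{ij}}\Big)^{5/2}\|\Psi\|^2 .
$$

Therefore $K_n\ge(1-\epsilon)\sum u_j(j/d_{ij})$.

For fixed $j<n$ we have $\sum_i(x_{i+j}-x_i)\le jX$. The mean of $d_{ij}/j$ over the $n-j$ values of $i$ is thus at most $(X+nY)/(n-j)$. The function $s\mapsto u_j(1/s)$ is convex and decreasing. With $\Lambda=n/(X+nY)$, Jensen's inequality gives

$$
\sum_iu_j(j/d_{ij})\ge(n-j)\,u_j\big((1-j/n)\Lambda\big)\ge n(1-j/n)^4u_j(\Lambda)\ge(n-4j)\,u_j(\Lambda).
$$

For $j\ge n$ the last expression is negative, so we may sum over all $j\ge1$. ∎

Next we bound the energy by a tangent to $u$, for every occupation of a cell.

**Lemma 2.** *For $n$ particles in a rectangle of length $(1+\delta)\ell$ and height $(1+\delta)h$,*

$$
K_n-\frac{u'}{\ell}n^2\ge n\,(u-\lambda u'-C\delta u).
$$

*Proof.* Put $t=n\delta$, so that $n/\ell=t\lambda$. We need $K_n/n\ge u+(t-1)\lambda u'-C\delta u$. By (4) the right side is negative for $t\le\frac12$, and it never exceeds $3tu$. For $t\ge\frac12$, Lemma 1 gives

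$$
\frac{K_n}n\ge(1-C\delta)\,u\Big(\frac{t\lambda}{(1+\delta)(1+t\delta)}\Big). \tag{7}
$$

Let $t_1=50C_0$. For $1\le t\le t_1/\delta$, the right side of (7) is at least $ct^{5/2}u$. This exceeds $3tu$ once $t$ is larger than an absolute constant $t_0$. For $\frac12\le t\le t_0$, the right side of (7) is at least $u(t\lambda)-C\delta u$, and convexity of $u$ gives the claim.

For $t>t_1/\delta$, localize with width $\frac12$ on a square grid of spacing $s$, where $s^2=t_1\ell h/n=t_1a^2\delta/t<h^2$. At most $25\ell h/s^2=n/(2C_0)$ cells meet the rectangle. By Lemma 1, a cell with $m$ particles has energy at least $\frac12(m-C_0)_+\,u(1/(3s))$. Summing and using (4),

$$
\frac{K_n}n\ge\frac14u\Big(\frac1{3s}\Big)-\frac C{s^2}\ge\Big[c\Big(\frac t\delta\Big)^{5/4}-C\sigma^2\frac t\delta\Big]u\ge3tu
$$

for small $\delta$. ∎

### C. The interaction between stripes

We now use a positive definite minorant of the potential, following the linear programming method of Cohn and Kumar [17]. Our minorant is modelled on their one dimensional construction. It touches $y^2/r^5$ along entire lines:

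$$
f(\mathbf r)=\frac{y^2-(b/\pi)^2\sin^2(\pi y/b)}{r^5}. \tag{8}
$$

Let $p_y(x)=\frac34y^4/r^5$. For $y\neq0$ this is an even probability density in $x$, with variance $y^2/2$.

**Lemma 3.** *We have $0\le f\le2Ab^{-2}p_y(x)$ and $\int f=4A/b$. The Fourier transform $\hat f$ is continuous and nonnegative, and it is strictly positive for $|k_y|<2\pi/b$.*

*Proof.* With $q=2\pi/b$, Taylor's formula for $\cos qy$ in the variable $q$ gives

$$
f(\mathbf r)=\frac{y^4}{r^5}\cdot\frac1{6q^2}\int_{-q}^q(q-|s|)^3\cos(sy)\,ds .
$$

This proves the upper bound, and $f\ge0$ is clear from (8). Since $f$ is integrable, $\hat f$ is continuous.

In polar coordinates, $y^4/r^5=(\frac38-\frac12\cos2\phi+\frac18\cos4\phi)/r$. The transform of $\cos(m\phi)/r$ is $2\pi(-i)^m\cos(m\phi_k)/k$, so that of $y^4/r^5$ is $2\pi k_x^4/k^5$. For $k_x\ne0$ we obtain

$$
\hat f(\mathbf k)=\frac{\pi}{3q^2}\int_{-q}^q\frac{(q-|s|)^3\,k_x^4}{[k_x^2+(k_y-s)^2]^{5/2}}\,ds>0 .
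$$

Letting $k_x\to0$ gives $\hat f(0,k_y)=\frac{4\pi}{9q^2}(q-|k_y|)_+^3$. In particular $\hat f(0)=4A/b$. ∎

The function $f$ is singular at the origin, so we smooth it along $x$. Take $\chi$ of width $\delta$ and let $w=\chi^2*\chi^2$. This function is even, is supported in $[-2,2]$, and satisfies

$$
0\le w\le1,\qquad \int w=1,\qquad w(0)\ge1-\delta,\qquad |w''|\le C/\delta,\qquad \hat w\ge0 .
$$

Define

$$
F(\mathbf r)=\frac{w(0)}\ell\int f(x-x',y)\,w(x'/\ell)\,dx',
$$

$$
W(\mathbf r)=w(x/\ell)\,w(y/h),\qquad G(\mathbf r)=\frac{(b/\pi)^2\sin^2(\pi y/b)}{(b+r)^5}.
$$

The ratio $f/p_y$ is a continuous function of $y$ alone, so $F$ extends continuously to $y=0$. We use this extension, for which $F(0)\le2A/(b^2\ell)$. The transform $\hat F=w(0)\hat f(\mathbf k)\hat w(\ell k_x)$ is nonnegative.

**Lemma 4.** *For $\mathbf r\neq0$,*

$$
(1+C\delta)V\ge F+G+WV-\frac{2A}{b^2\ell}W .
$$

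*Proof.* For $r>\ell/\delta$ we have $W=0$. The convolution shifts $x$ by at most $2\delta r$, so $F\le(1+C\delta)f$. The claim follows from $f+G\le y^2/r^5\le V$.

For $r\le\ell/\delta$, use Lemma 3, the variance of $p_y$, and Taylor's formula for $w$ in each variable:

$$
F\le\frac{2A}{b^2\ell}\,w(0)\Big[w(x/\ell)+\frac{Cy^2}{\delta\ell^2}\Big]\le\frac{2A}{b^2\ell}W+\frac{Cy^2}{b^2\ell\,\delta h^2}.
$$

In this region $y^2\le(\ell/\delta)^5V$. The last term is therefore at most $C\sigma^2\delta^{-12}V=C\delta^2V$. Likewise $G\le y^2/b^5\le\delta^{25}V$. Finally $WV\le V$. ∎

Let $Q$ be a rectangle with sides parallel to the axes and at least $b/\delta^2$ long. Let $Q'$ be its concentric dilation by the factor $1+2\delta$. For $n$ points in $Q$, put $\xi=\sum_i\delta_{\mathbf r_i}-\rho1_{Q'}$ and

$$
\mathcal R=D^2\sum_{i<j}G(\mathbf r_i-\mathbf r_j)+\frac{D^2}2\iint F(\mathbf r-\mathbf r')\,d\xi\,d\xi .
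$$

Both terms are nonnegative.

**Proposition 5.** *Every state of $n$ particles confined to $Q$ satisfies*

$$
\langle H_n^0\rangle\ge(1-C\delta)\mu n-(1+C\delta)P|Q|+\tfrac12\langle\mathcal R\rangle .
$$

*Proof.* Localize with width $\delta$ on a grid with spacings $\ell,h$, and average over its translations. Two particles then share a label with probability $W(\mathbf r_i-\mathbf r_j)$. By (4), the localization costs $C\lambda^2\delta^{-4}\le C\delta u$ per particle. Since $2AD^2/b^2=2u'$, Lemma 2 gives

$$
-\frac12\sum_i\nabla_i^2+D^2\sum_{i<j}\Big(WV-\frac{2A}{b^2\ell}W\Big)(\mathbf r_i-\mathbf r_j)\ge n(u-\lambda u'-C\delta u). \tag{9}
$$

Next we complete the square:

$$
\sum_{i<j}F(\mathbf r_i-\mathbf r_j)=\frac12\iint F\,d\xi\,d\xi-\frac n2F(0)+\rho\sum_i\int_{Q'}F(\mathbf r_i-\mathbf r)\,d^2r-\frac{\rho^2}2\iint_{Q'\times Q'}F .
$$

Here $D^2F(0)\le6\delta u$ and $D^2\rho\int F=4w(0)\lambda u'$. Each particle is at distance at least $b/\delta$ from the boundary of $Q'$. At such distances $F\le Cr^{-3}$, so the part of $\int F$ lying outside $Q'$ is at most $C\delta/b$. Hence

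$$
D^2\sum_{i<j}(F+G)(\mathbf r_i-\mathbf r_j)\ge\mathcal R+n(4\lambda u'-C\delta u)-2\rho\lambda u'|Q'| . \tag{10}
$$

By Lemma 4, the left sides of (9) and (10) add up to at most $(1+C\delta)H_n^0$. The claim follows from (3). ∎

### D. The structure of low energy configurations

A small remainder $\mathcal R$ forces stripes. Its first term puts the particles on equally spaced lines, and its second term makes them fill those lines evenly.

**Lemma 6.** *Fix $\varphi$ as in (6) and $\eta>0$. For $\sigma$ small enough, depending only on $\varphi$ and $\eta$, every configuration in $Q$ satisfies*

$$
\big|n-\rho|Q|\big|+\sum_i|\Delta_i(\varphi)|\le\eta\,(n+\rho|Q|)+C_{\varphi,\eta}\,\mathcal R/u .
$$

*Proof.* Measure lengths in units of $b$, and let $\nu=\sigma\sum_i\delta_{\mathbf r_i}$ and $\bar\xi=\nu-1_{Q'}$. Put

$$
I_1=\iint\frac{\sin^2\pi(y-y')}{(1+|\mathbf r-\mathbf r'|)^5}\,d\nu\,d\nu,\qquad I_2=\iint F\,d\bar\xi\,d\bar\xi .
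$$

Scaling gives $I_1+I_2\le C\sigma\mathcal R/u$. Below, $o(1)$ refers to $\sigma\to0$ and is uniform in $Q$ and in the configuration.

Call a Schwartz function $\psi$ *admissible* if $\hat\psi$ has compact support in the strip $|k_y|<2\pi$. Since $\ell/b\to0$, we have $\hat F\to\hat f$ locally uniformly. Lemma 3 and Plancherel's theorem then give, for admissible $\psi$ and small $\sigma$,

$$
\|\psi*\bar\xi\|_2^2\le C_\psi I_2 . \tag{11}
$$

Fix an admissible $\psi_0\ge0$ of integral 1 that is strictly positive for $r\le2$. Summing over the unit squares $B$ of a tiling, we get

$$
\Xi:=\sum_B\nu(B)^2\le C\|\psi_0*\nu\|_2^2\le C(|Q|+I_2).
$$

By the Cauchy–Schwarz inequality, $\iint(1+|\mathbf r-\mathbf r'|)^{-3}d\nu\,d\nu\le C\,\Xi$. Integrating $\psi_0*\bar\xi$ over the threefold dilation of $Q$ and using (11) gives

$$
\big|\nu(Q)-|Q|\big|\le o(1)\big(\nu(Q)+|Q|\big)+C\sqrt{|Q|I_2}. \tag{12}
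$$

Suppose first that $\hat\varphi$ is smooth and compactly supported. Take $\chi$ of width $\frac12$ and define $\theta$ by $\hat\theta(k)=\chi(k/2\pi)^2$. Poisson summation shows that $\theta(0)=1$ and that $\theta$ vanishes at the other integers. Also $\int\theta=1$. The function

$$
\psi(x,y)=\sum_{k\in\mathbb Z}\varphi(x,k)\,\theta(y-k)
$$

is admissible, and $\int\psi=\sum_k\int\varphi(x,k)\,dx$. It agrees with $\varphi$ on the lines $y\in\mathbb Z$, so

$$
|\varphi-\psi|\le C_\varphi|\sin\pi y|\,(1+r)^{-5}.
$$

Replacing $\varphi$ by $\psi$ in the particle sum of (6) therefore changes $\sigma\sum_i|\Delta_i|$ by at most $C_\varphi\sqrt{\Xi I_1}$.

After this replacement, $\Delta_i=g(\mathbf r_i)+o(1)$, where $g(\mathbf r)=\int\psi(\mathbf r'-\mathbf r)\,d\bar\xi(\mathbf r')$. The derivatives of $\psi$ are also admissible. The Sobolev inequality on unit squares and (11) give $\sum_B\sup_B|g|^2\le C_\varphi I_2$. Consequently

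$$
\sigma\sum_i|\Delta_i(\varphi)|\le C_\varphi\sqrt{\Xi\,(I_1+I_2)}+o(1)\,\nu(Q). \tag{13}
$$

A continuous $\varphi$ of compact support can be approximated by functions of this kind in the norm $\sup(1+r)^3|\varphi|$. An error $\eta'$ in this norm changes the left side of (13) by at most $C\eta'(\Xi+\nu(Q))$. Choose $\eta'$ small, apply Young's inequality to the square roots in (12) and (13), and divide by $\sigma$. ∎

### E. The trial state

**Lemma 7.** *Consider a rectangular block of sites $(ia,kb)$ with $n\ge1/\delta$ sites per row. There is a bosonic state with one particle within $\delta a$ of each site in both coordinates, whose energy per particle for $H^0$ is at most $(1+C\delta)e$. The same holds if the block is closed into a torus and $V$ is summed over periodic images.*

*Proof.* For each $x_i$ use a smooth bump supported within $\delta a$ of its site. This costs $C(\delta a)^{-2}\le C\delta u$ per particle.

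Within a row we use $V\le\epsilon|x|^{-3}+y^2|x|^{-5}$. The remaining energy of the row is then at most $(1+C\delta)[n\zeta(3)\epsilon D^2\lambda^3+\langle M\rangle]$, where

$$
M=-\frac12\sum_{i=1}^n\partial_{y_i}^2+D^2\lambda^5\sum_{i=1}^n\sum_{j\ge1}\frac{(y_{i+j}-y_i)^2}{j^5}
$$

and indices are taken modulo $n$. Decomposing into normal modes, and using that $\sqrt S$ is Lipschitz,

$$
\inf\operatorname{spec}M=D\lambda^{5/2}\sum_{m=1}^n\sqrt{S(2\pi m/n)}\le(n+C)\,\kappa D\lambda^{5/2}.
$$

Take an approximate minimizer of $M$, and localize each $y_i$ with width $\frac12$ on a grid of spacing $\delta a/2$. At least one of the pieces has normalized energy at most $\inf\operatorname{spec}M+Cn(\delta a)^{-2}$.

Translate this piece so that $\langle y_i\rangle=0$ for all $i$. The energy does not increase, because the potential is a nonnegative quadratic form. Now $|y_i|\le\delta a$. We use this function in every row, centred on that row.

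For particles in different rows, $V$ is at most $y^2/r^5+C\sigma r^{-3}$ evaluated at the difference of their sites. Summing over a row at distance $|k|b$ gives at most $(\frac43+C\sigma)\lambda/(kb)^2$. The energy per particle between rows is thus at most $(1+C\sigma)AD^2\lambda/b^2=(1+C\sigma)\lambda u'$.

The particles have disjoint supports, so symmetrization leaves the energy unchanged. All the sums above already include the periodic images. ∎

## IV. Results

### A. Structure of the trapped gas

**Theorem 1.** *Fix $D>0$. Let $N\to\infty$, and let $\epsilon=\epsilon_N\ge0$ tend to zero at any rate, the case $\epsilon\equiv0$ included. Then*

$$
E_N/\mathcal E_N\to1 .
$$

*Every sequence of bosonic states with $\langle H_N\rangle/\mathcal E_N\to1$ has the following properties.*

*(a) Its density profile is that of (5): for every bounded Lipschitz function $\Phi$,*

$$
\frac1N\sum_i\Phi(\mathbf r_i/R)-\frac1N\int\Phi(\mathbf r/R)\,\rho\,d^2r\to0\quad\text{in probability.}
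$$

*(b) It is striped, with $b$ and $\sigma$ in (6) evaluated at the position of particle 1. This particle lies in the disc $r<R$ with probability tending to one.*

*In particular, (a) and (b) hold for ground states and for Gibbs states at temperatures $T=o(\mu_N/\ln N)$.*

Because the rate is arbitrary, any prescribed accuracy is attained on a fixed interval of angles starting at $\Theta_c$, for all large $N$.

*Proof.* Constants may now depend on $D$. By (5), $\mu_N\to\infty$. For $\mu\ge1$, Eqs. (1) and (3) give

$$
c\mu^{1/3}\le\lambda\le C\mu^{2/5},\qquad b\le C\mu^{-3/10},\qquad \sigma\ge c\mu^{-1/10},\qquad c\le\rho\le C\mu^{7/10}.
$$

Set $\tau=1/\ln\mu_N$ and tile the plane with unit squares centred at points $\mathbf z_\alpha$. Call a square *inner* if $\mu_\alpha=\mu_N-z_\alpha^2/2\ge\tau\mu_N$.

Uniformly over the inner squares, $\sigma\to0$ and $b/\delta^2\to0$. Across one such square $r^2/2$ varies by $O(\sqrt{\mu_N})=o(\mu_\alpha)$, so the local quantities vary by factors $1+o(1)$. By convexity of $P$, the region where the local chemical potential is below $t\mu_N$ carries mass

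$$
2\pi P(t\mu_N)\le tN\qquad(0<t<1). \tag{14}
$$

*Lower bound.* Localize on this grid with width $\tau$, at a cost $C\tau^{-2}=o(\mu_N)$ per particle. A particle whose label is not inner has trap energy at least $(1-o(1))\mu_N$. In each inner cell, apply Proposition 5 with $\mu=\mu_\alpha$ and add the trap energy. Summing over cells and using (5), we find

$$
\langle H_N\rangle\ge\mathcal E_N-o(\mu_NN)+\frac12\Big\langle\sum_{\alpha\ \mathrm{inner}}\mathcal R_\alpha\Big\rangle . \tag{15}
$$

The last average includes the random labels. The error is uniform in the position of the grid, over which we also average.

*Upper bound.* In each inner square, fill the concentric square of side $1-\tau$ with the state of Lemma 7 at $\mu=\mu_\alpha$. Different squares interact with energy at most $C\mu_N^{7/10}\tau^{-3}=o(\mu_N)$ per particle. By (14), the resulting state has $(1-o(1))N$ particles, and its energy is at most $(1+o(1))\mathcal E_N$.

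Carry out this construction with $(1+t)N$ in place of $N$, and trace out the surplus particles. This cannot raise the energy, since all terms of the Hamiltonian are nonnegative. As $\mathcal E_{(1+t)N}\le(1+Ct)\mathcal E_N$ and $t>0$ is arbitrarily small, we obtain $E_N\le(1+o(1))\mathcal E_N$.

*Structure.* For the states in question, (15) gives $\langle\sum_\alpha\mathcal R_\alpha\rangle=o(\mu_NN)$. Fix $t>0$ and consider the cells with $\mu_\alpha\ge t\mu_N$, where $u\ge ct\mu_N$. Sum Lemma 6 over these cells, then let $N\to\infty$ and afterwards $\eta\to0$. The summed left side has mean $o(N)$.

In particular, the cell occupations match $\rho$ up to a total mean error $o(N)$. By (14), these cells contain at least $(1-t-o(1))N$ particles on average. Letting $t\to0$ proves (a).

The same bound controls $\Delta_i$ when it is computed from the particles sharing the label of $i$. This agrees with (6) unless particle $i$ is within $C_\varphi(\tau+b)$ of a grid line. After averaging over the grid, that event has probability $o(1)$. Finally, evaluating $b$ and $\sigma$ at $\mathbf r_i$ rather than at $\mathbf z_\alpha$ changes them by factors $1+o(1)$. Uniform continuity of $\varphi$ shows that this does not affect the limit, which proves (b).

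*Gibbs states.* Let $\mathcal S$ be the entropy. Dropping the interaction and the symmetry constraint gives $\operatorname{Tr}\exp(-H_N/\mu_N)\le\mu_N^{2N}$. The Gibbs variational principle, used at the temperatures $\mu_N$ and $T$, yields

$$
\mathcal S\le\langle H_N\rangle/\mu_N+2N\ln\mu_N,\qquad \langle H_N\rangle\le E_N+T\mathcal S .
$$

Since $\mu_N\le CN$, the hypothesis on $T$ gives $\langle H_N\rangle=(1+o(1))\mathcal E_N$. ∎

### B. Energy at the critical angle

For $\epsilon=0$, Eqs. (3) and (5) give $\mu=\frac{17}2\kappa D\lambda^{5/2}$ and $N=15\sqrt5\,\kappa^{3/2}D^{1/2}\lambda_0^{17/4}$, where $\lambda_0$ is the central line density. Integrating $d\mathcal E_N/dN=\mu_N$, we obtain the following.

**Corollary.** *At $\Theta=\Theta_c$, as $N\to\infty$,*

$$
\frac{E_N}N\sim\frac{289}{54}\Big(\frac{\kappa^2D^{12}N^{10}}{1125^5}\Big)^{1/17}\simeq0.671\,D^{12/17}N^{10/17}. \tag{16}
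$$

*The density is proportional to $(1-r^2/R^2)^{7/10}$, and the local stripe spacing is*

$$
b(r)=\Big(\frac{4\pi^2D}{45\kappa}\Big)^{1/2}\lambda_0^{-3/4}\Big(1-\frac{r^2}{R^2}\Big)^{-3/10}.
$$

The cloud is thus circular to leading order, despite the strong anisotropy of the interaction. The central spacing scales as $N^{-3/17}$, and $R/b(0)$ grows as $N^{8/17}$.

The table compares (16) with the energies per particle published in [8] for $D=5$ and $\Theta=55^\circ$, where $\epsilon\simeq0.013$.

| | $N=3$ | $N=19$ | $N=100$ |
|---|---|---|---|
| Monte Carlo [8] | 2.939 | 11.278 | 32.371 |
| Eq. (16) | 4.0 | 11.8 | 31.4 |
| Eq. (5) without the zero point term | 3.0 | 9.0 | 24.4 |

Equation (16) has no adjustable parameter, and it differs from the data by about 5% at $N=19$ and 3% at $N=100$. The comparison is only indicative. The three particle system is a single stripe, and even at $N=100$ the central value of $\sigma$ is about 0.45.

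### C. Uniform gas and superfluidity

Now take $N=\rho|\Omega|$ particles on a rectangular torus $\Omega$, with no trap and with $V$ summed over periodic images. Let the sides be integer multiples of $a$ and $b$ respectively, both at least $2b\sigma^{-2/7}$ long.

We define the superfluid fraction along $y$ by $\rho_S/\rho=\limsup_{v\to0}2[E(v)-E(0)]/(Nv^2)$. Here $E(v)$ is the ground state energy after replacing each $-i\partial_{y_j}$ by $-i\partial_{y_j}+v$. The definition along $x$ is analogous. A translation invariant system at $T=0$ responds to small $v$ by moving as a whole, so we test superfluidity with a pinning potential.

**Theorem 2.** *For $\sigma$ below an absolute constant, the following hold uniformly in the size of $\Omega$.*

*(a) The ground state energy $E$ satisfies*

$$
\Big|\frac{E}{Ne(\rho)}-1\Big|\le C\sigma^{1/7}.
$$

*(b) As $\sigma\to0$, the ground states are striped, and the fraction $n_0$ of particles with zero momentum tends to zero.*

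*(c) If the one body potential $\gamma e\sin^2(\pi y/b)$ is added, with $0<\gamma\le1$, then $\rho_S/\rho\le C\sigma^{1/7}/\gamma$ along $y$. The same bound holds along $x$ for the potential $\gamma e\sin^2(\pi x/a)$.*

At the critical angle, the equation of state in (a) and the spacing in (b) are

$$
e(\rho)=\frac72\,\kappa^{2/7}\Big(\frac{4\pi^2}{45}\Big)^{5/7}D^{12/7}\rho^{10/7},\qquad b=\Big(\frac{4\pi^2D}{45\kappa}\Big)^{2/7}\rho^{-3/7}. \tag{17}
$$

*Proof.* Lemma 7 gives the upper bound in (a). For the lower bound, localize with width $\delta$ on a $2\times2$ grid, at a cost of at most $C\delta u$ per particle. Each cell embeds in the plane, and the periodic potential is at least $V$. Proposition 5 and the identity $\mu N-P|\Omega|=eN$ give

$$
\langle H^0_N\rangle\ge(1-C\delta)eN+\tfrac12\Big\langle\sum_\alpha\mathcal R_\alpha\Big\rangle .
$$

This proves (a). The stripe property follows from Lemma 6, exactly as in Theorem 1.

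For $n_0$ we use the argument of Penrose and Onsager [18]. Writing $\mathbf X$ for the positions of particles $2,\dots,N$,

$$
n_0=|\Omega|^{-1}\int d\mathbf X\,\Big|\int\Psi(\mathbf r,\mathbf X)\,d^2r\Big|^2 .
$$

Fix $0<\eta<1$. Let $B(\mathbf X)$ be the set of $\mathbf r$ for which $\mathbf r+[-b,b]\times[-\eta b,\eta b]$ contains at least $1/\sigma$ points of $\mathbf X$. Its area is at most $4\eta b^2\sigma N=4\eta|\Omega|$.

By the stripe property, the rectangle centred at $\mathbf r_1$ contains $(2+o(1))/\sigma$ particles with probability tending to one. Hence $\mathbf r_1\in B(\mathbf X)$ with probability tending to one. Splitting the inner integral over $B$ and its complement, the Cauchy–Schwarz inequality gives $\sqrt{n_0}\le2\sqrt\eta+o(1)$. Since $\eta$ is arbitrary, (b) follows.

For (c), the pinning potential adds at most $C\delta^2eN$ to the energy of the trial state. The lower bound on $H_N^0$ then implies $\langle\sin^2(\pi y_1/b)\rangle\le C\delta/\gamma$ in a ground state $\Psi$, which we may take real.

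Following Leggett [19], use the trial function $\Psi\exp[-iv\sum_j\phi(y_j)]$ with $\phi'(y)=\cos(2\pi y/b)$. It gives

$$
\rho_S/\rho\le\big\langle(1-\phi'(y_1))^2\big\rangle=4\big\langle\sin^4(\pi y_1/b)\big\rangle\le C\delta/\gamma .
$$

The proof along $x$ is identical. ∎

A pinning potential equal to any fixed fraction of the energy per particle, however small, therefore removes the superfluid response as $\sigma\to0$.

### D. Comparison with the classical system

At $\Theta_c$ the classical energy has infimum zero, since all particles can be placed on the $x$ axis arbitrarily close to the origin. Both the energy (16) and the array of stripes are therefore quantum effects. The mechanism is the one identified by Simon [20]: transverse zero point motion raises the energy along a classically flat valley.

The two terms of (1) are comparable at the centre of the trap when $\epsilon$ is of order $D^{-16/17}N^{-2/17}$. Well above this value, Theorem 1 gives $E_N/N\propto\epsilon^{1/10}D^{4/5}N^{3/5}$. This is the power of $N$ expected from the local density theory of classical Riesz gases [21]. Well below it, (16) applies.

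For $N=100$ and $\Theta=55^\circ$, the classical term of (1) is only about 9% of the zero point term at the centre. The most tilted systems of [8] thus lie on the quantum side of the crossover. By (2), the zero point term also reduces $b$ at fixed density. This is consistent with the observation in [8] that 19 bosons at $\Theta=57^\circ$ form four stripes, while the cold classical system forms three.

## V. Conclusions

We have proved that a large trapped gas of dipolar bosons forms stripes at and near the critical tilt, in the ground state and at low temperature. The energy, the density profile and the stripe spacing all follow from the single formula (2), which is asymptotically exact throughout the crossover from classical to quantum stripes. At the critical angle it gives the laws (16) and (17).

The stripe order established here is local: it holds over any fixed number of periods as $\sigma\to0$. We do not prove long range order at fixed $\sigma$, and we make no claim about the shells found far from $\Theta_c$. Our bounds on the condensate and superfluid fractions concern the uniform gas and vanish only in the limit. They do not decide whether a small superfluid fraction survives at finite density, which is the point at issue in [4,5].
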